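\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\D{\mathcal D}
\def\C{\mathcal C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\spt}{spt}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\par\medskip\noindent\fbox{#1}\ }

\title[Sharp $L^p$ theory for parabolic equations]{On the sharp $L^p$ theory of parabolic equations with a measurable coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K10, 35R05, 35B65, 42B20}
\keywords{Parabolic equations, measurable coefficients, maximal regularity, convex integration, staircase laminates}

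\begin{document}

\begin{abstract}
We prove that the Cauchy problem for $\partial_tu-a(t,x)\Delta u=f$ is well posed in $W^{1,2}_p$ for every measurable $a$ with $1/K\le a\le K$ if and only if $\frac{2K}{K+1}<p<\frac{2K}{K-1}$. In one space dimension this settles the range $3/2\le p\le 3$ left open by Krylov, and gives the optimal exponent in the parabolic Meyers estimate. We also show that $(\partial_t+\Delta)(\partial_t-\Delta)^{-1}$ has norm $\max\{p-1,\frac1{p-1}\}$ on $L^p(\R^{1+n})$ for every $n$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{CP}
\begin{cases}
\partial_tu-a(t,x)\Delta u=f,&\text{in }\Pi\doteq(0,T)\times\R^n,\\
u(0,\cdot)=0,
\end{cases}
\end{equation}
where $n\ge1$, $0<T<\infty$, and $a$ is a measurable function with
\begin{equation}\label{ell}
\frac1K\le a\le K
\end{equation}
for some $K>1$. After a rescaling of time, any pair of bounds $0<\lambda\le a\le\Lambda$ takes this form with $K=\sqrt{\Lambda/\lambda}$. For $n=1$, \eqref{CP} is the general uniformly parabolic equation in nondivergence form without lower order terms. We call \eqref{CP} \emph{well posed in $W^{1,2}_p$} if it has exactly one solution $u\in W^{1,2}_p(\Pi)$ for each $f\in L^p(\Pi)$.

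It is classical that \eqref{CP} is well posed for $p=2$, and for $p$ in a small interval around $2$ which depends on $K$. In \cite{KRY}, Krylov showed that already for $n=1$ well-posedness can fail for every $p\in(1,3/2)\cup(3,\infty)$. The range $3/2\le p\le3$, $p\ne2$, was left open there; see also the survey \cite{DON}. The situation is similar for the equation $\partial_tv=\partial_x(a\partial_xv)$. The derivative of a weak solution lies in $L^{2+\eps}_\loc$ by \cite{GS}, but to our knowledge the best $\eps$ was not known. By contrast, for elliptic equations in the plane the sharp exponents follow from Astala's theorem, see \cite{AST,AIS,PV,FAR,AFS}. Our main result gives the complete answer for \eqref{CP}. Set
\[
q_K\doteq\frac{2K}{K+1},\qquad p_K\doteq\frac{2K}{K-1}.
\]

\begin{theorem}\label{main}
Let $n\ge1$ and $K>1$. If $q_K<p<p_K$, then \eqref{CP} is well posed in $W^{1,2}_p$ for every $a$ satisfying \eqref{ell}. Conversely, there is a coefficient $a$ satisfying \eqref{ell} for which \eqref{CP} is not well posed in $W^{1,2}_p$ for any $p\in(1,q_K]\cup[p_K,\infty)$.
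\end{theorem}

Since $q_K,p_K\to2$ as $K\to\infty$, the only exponent which works for all bounded and uniformly positive coefficients is $p=2$. The negative part of Theorem \ref{main} rests on the first of the following two examples.

\begin{theorem}\label{examples}
Let $Q\subset\R^{1+n}$ be a ball and $K>1$. In each of the cases below there are a coefficient $a$ satisfying \eqref{ell} and a solution of $\partial_tu=a\Delta u$ a.e.\ in $Q$ with the stated properties.
\begin{enumerate}[\rm(i)]
\item $u\in W^{1,2}_r(Q)$ for all $r<p_K$, the function $u-t-\frac{|x|^2}{2n}$ has compact support in $Q$, and $\Delta u\notin L^{p_K}(Q)$.
\item $u\in W^{1,2}_r(Q)$ for all $r<q_K$, and $u$ is continuous, compactly supported in $Q$ and not identically zero.
\end{enumerate}
\end{theorem}

Neither example can be improved.

\begin{theorem}\label{reg}
Let $\Omega\subset\R^{1+n}$ be open and let $a$ satisfy \eqref{ell}. If $u\in W^{1,2}_{q_K,\loc}(\Omega)$ solves $\partial_tu=a\Delta u$ a.e., then $\partial_tu,\Delta u\in L^{p_K,\infty}_\loc(\Omega)$.
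\end{theorem}

\begin{corollary}\label{div}
Let $n=1$ and let $a$ satisfy \eqref{ell}. If $v,\partial_xv\in L^{q_K}_\loc$ and $\partial_tv=\partial_x(a\partial_xv)$ in the sense of distributions, then $\partial_xv\in L^{p_K,\infty}_\loc$. One can replace neither $L^{p_K,\infty}$ by $L^{p_K}$, nor $q_K$ by a smaller exponent.
\end{corollary}

The corollary is one-dimensional: we do not determine the optimal exponent for equations in divergence form when $n\ge2$.

The positive results come from a sharp form of maximal regularity. Let $M$ be a $\sigma$-finite measure space, and let $L$ be a nonnegative self-adjoint operator on $L^2(M)$ such that $e^{-tL}$ is a contraction for the $L^1$ norm for all $t>0$. We write $D_p(L)$ for the domain of $L$ in $L^p(M)$, and $p^*\doteq\max\{p,\frac p{p-1}\}$.

\begin{theorem}\label{sharp}
For $1<p<\infty$ and $u\in W^{1,p}(\R;L^p(M))\cap L^p(\R;D_p(L))$,
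\begin{equation}\label{ineq}
\|\partial_tu-Lu\|_{L^p(\R\times M)}\le(p^*-1)\|\partial_tu+Lu\|_{L^p(\R\times M)}.
\end{equation}
For $L=-\Delta$ on $\R^n$ the constant is optimal, for every $n\ge1$ and every $p$.
\end{theorem}

With some constant depending on $p$, \eqref{ineq} is due to Lamberton \cite{LAM}. The value $p^*-1$ is Burkholder's constant for martingale transforms \cite{BUR}. It is also the norm of the difference of two squared Riesz transforms \cite{BM,GMS,BSV}, but those results concern even symbols and do not cover the heat operator. For very recent work on the elliptic counterparts of \eqref{ineq}, which we do not use, see \cite{MTY} and its references.

The examples are obtained by the scheme with which De Philippis and Tione \cite{DT} produced singular solutions of the Monge-Amp\`ere equation. There, one climbs a \emph{staircase laminate} at exactly the critical rate, on nested open sets and with summable errors, while the Hessian stays inside a prescribed open set. Our starting point is that the pair $(\partial_tu,\Delta u)$ can be laminated like a diagonal Hessian, because oscillations in $t$ move only the first entry and oscillations in $x$ move only the second. Staircase laminates were introduced by Faraco \cite{FAR}, and ours are small modifications of those in \cite{FAR,AFS}. The iteration for Theorem \ref{examples}(ii) is in the spirit of \cite{KMSX}. Laminates with anisotropic scaling appear in \cite{KSW}, and recent applications of laminates to elliptic equations in nondivergence form can be found in \cite{LST,CTW}.

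To prove Theorem \ref{sharp} we establish an integral inequality for Burkholder's weak type function, and then integrate it over scales as in \cite{BMS}. The proof of that inequality decomposes the datum by means of an obstacle problem. This idea is borrowed from the weak type estimate for the Riesz transform in \cite{OSS}.

\subsection{Notation}
All functions are real valued. The space $W^{1,2}_p$ consists of the functions $u$ with $u,\nabla u,\nabla^2u,\partial_tu\in L^p$, where $\nabla$ is the gradient in $x$, and $L^{p,\infty}$ is the weak $L^p$ space. We set
\[
\D u\doteq(\partial_tu,\Delta u),\qquad k\doteq\frac{K-1}{K+1},\qquad \C\doteq\{(X,Y)\in\R^2:|X-Y|\le k|X+Y|\},
\]
so that $q_K=1+k$ and $p_K=1+1/k$. A function $u$ solves $\partial_tu=a\Delta u$ for some $a$ satisfying \eqref{ell} if and only if $\D u\in\C$ a.e. The interior of $\C$ is $U=U^+\cup(-U^+)$, where $U^+\doteq\{0<Y/K<X<KY\}$. For $(X,Y)\in\R^2$ we write
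\[
\rho\doteq\frac{|X+Y|+|X-Y|}2=\max\{|X|,|Y|\},\qquad m\doteq\frac{|X+Y|-|X-Y|}2,
\]
and note that $XY=\rho m$. Finally, for $1<r<\infty$ and functions supported in a fixed ball, $\|\D u\|_{L^r}$ controls the $W^{1,2}_r$ norm, by the Calder\'on-Zygmund and Poincar\'e inequalities in $x$.

\section{Laminates of finite order}

Two distinct points of $\R^2$ will be called \emph{connected} if they have one coordinate in common. The next lemma realizes a single splitting.

\begin{lemma}\label{simple}
Let $\Omega\subset\R^{1+n}$ be open, bounded and nonempty. Let $B,C\in\R^2$ be connected, $\lambda\in(0,1)$ and $A=\lambda B+(1-\lambda)C$. For every $\eps\in(0,1)$ there are $\varphi\in C_c^\infty(\Omega)$ and disjoint open sets $\Omega_B,\Omega_C\subset\Omega$ such that:
\begin{enumerate}
\item $|\varphi|\le\eps$ and $\dist(A+\D\varphi,[B,C])\le\eps$ in $\Omega$;
\item $A+\D\varphi=B$ in $\Omega_B$ and $A+\D\varphi=C$ in $\Omega_C$;
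\item $|\Omega_B|\ge(1-\eps)\lambda|\Omega|$ and $|\Omega_C|\ge(1-\eps)(1-\lambda)|\Omega|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By mollifying a step function we find a smooth $1$-periodic $\omega:\R\to[-\lambda,1-\lambda]$ with zero mean, which equals $1-\lambda$ on a periodic open set of density larger than $(1-\frac\eps2)\lambda$, and $-\lambda$ on one of density larger than $(1-\frac\eps2)(1-\lambda)$. Let $\omega_1,\omega_2$ be periodic with $\omega_1'=\omega_2''=\omega$. Take $\eta\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on an open set $\Omega'$ with $|\Omega'|>(1-\frac\eps2)|\Omega|$, and put
\[
\varphi\doteq
\begin{cases}
dN^{-1}\eta\,\omega_1(Nt),&\text{if }B-C=(d,0),\\
dN^{-2}\eta\,\omega_2(Nx_1),&\text{if }B-C=(0,d).
\end{cases}
\]
With $y=t$ in the first case and $y=x_1$ in the second,
\[
\D\varphi=\eta\,\omega(Ny)(B-C)+O(N^{-1}),
\]
and the error vanishes in $\Omega'$. Since $A+\eta\,\omega(Ny)(B-C)\in[B,C]$, all three properties hold for $N$ large.
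\end{proof}

\begin{definition}
A \emph{laminate of finite order} with barycenter $A$ is a probability measure $\nu=\sum_{i}\lambda_i\delta_{A_i}$ obtained from $\delta_A$ by finitely many \emph{splittings}
\[
\delta_{A'}\mapsto\lambda\delta_B+(1-\lambda)\delta_C,\qquad A'=\lambda B+(1-\lambda)C,
\]
of one of the atoms, with $B,C$ connected and $\lambda\in(0,1)$. Atoms are listed with repetitions. We denote by $\Sigma_\nu$ the union of $\{A\}$ and of the segments $[B,C]$ used in the process.
\end{definition}

\begin{lemma}\label{ind}
Let $\Omega$ be as in Lemma \ref{simple} and let $\nu=\sum_i\lambda_i\delta_{A_i}$ be a laminate of finite order with barycenter $A$. For every $\eps\in(0,1)$ there are $\varphi\in C_c^\infty(\Omega)$ and disjoint open sets $\Omega^i\subset\Omega$ such that:
\begin{enumerate}
\item $|\varphi|\le\eps$ and $\dist(A+\D\varphi,\Sigma_\nu)\le\eps$ in $\Omega$;
\item $A+\D\varphi=A_i$ in $\Omega^i$;
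\item $(1-\eps)\lambda_i|\Omega|\le|\Omega^i|\le(\lambda_i+\eps)|\Omega|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on the number of splittings. To split the atom $A_i$, add the function given by Lemma \ref{simple} on $\Omega^i$, using $\eps/2$ both there and in the inductive hypothesis. This gives (1), (2) and the lower bounds in (3). The upper bounds follow from the lower ones, because the sets are disjoint.
\end{proof}

\section{Proof of Theorem \ref{examples}}

We first build two staircases, and then use one for each part of the theorem.

\step{The two staircases.}
Fix an integer $j_0\ge p_K$. For $j\ge j_0$ let
\[
A_j\doteq(j,j),\qquad B_j\doteq\Big(\frac jK+1,\,j\Big),\qquad C_j\doteq\Big(j+1,\,\frac jK+1\Big).
\]
These points belong to $U^+$, since $j/K+1<j$. With $\alpha_j\doteq1-\frac{p_K}{2j}\in[\frac12,1)$ we can split horizontally and then vertically:
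\[
\delta_{A_j}\mapsto\alpha_j\delta_{(j+1,j)}+(1-\alpha_j)\delta_{B_j},\qquad
\delta_{(j+1,j)}\mapsto\alpha_j\delta_{A_{j+1}}+(1-\alpha_j)\delta_{C_j}.
\]
The resulting laminate $\nu_j$ has barycenter $A_j$ and gives mass $\alpha_j^2$ to $A_{j+1}$. As $U^+$ is convex,
\begin{equation}\label{inside}
\Sigma_{\nu_j}\subset U^+\cap\Big[\frac jK+1,\,j+1\Big]^2.
\end{equation}
The second staircase runs outside $\C$. Let $\tilde A_j\doteq(j,-j)$ and $\beta_j\doteq1-\frac{q_K}{2j+2q_K}$, and split
\begin{equation}\label{second}
\delta_{\tilde A_j}\mapsto\beta_j\delta_{(j+1,-j)}+(1-\beta_j)\delta_{-B_j},\qquad
\delta_{(j+1,-j)}\mapsto\beta_j\delta_{\tilde A_{j+1}}+(1-\beta_j)\delta_{C_j}.
\end{equation}
We have $\log\alpha_j^2=-p_K/j+O(j^{-2})$ and $\log\beta_j^2=-q_K/j+O(j^{-2})$. Hence
\begin{equation}\label{prod}
\prod_{i=j_0}^{j-1}\alpha_i^2\simeq j^{-p_K},\qquad\prod_{i=j_0}^{j-1}\beta_i^2\simeq j^{-q_K},
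\end{equation}
where $\simeq$ means equality up to positive factors bounded above and below independently of $j$.

\step{The inductive construction for (i).}
Start from $u_{j_0}\doteq j_0(t+\frac{|x|^2}{2n})$ and a ball $\Omega_{j_0}\Subset Q$. Suppose that $u_j$ is smooth, that $\D u_j\in U^+$ everywhere, and that $\D u_j=A_j$ on a nonempty open set $\Omega_j$. By \eqref{inside} we can choose $\eps_j\le2^{-j}$ such that the closed $\eps_j$-neighborhood of $\Sigma_{\nu_j}$ lies in $U^+$. Lemma \ref{ind}, applied to $\Omega_j$, $\nu_j$ and $\eps_j$, yields $\varphi_j\in C_c^\infty(\Omega_j)$. We set $u_{j+1}\doteq u_j+\varphi_j$, and let $\Omega_{j+1}\subset\Omega_j$ be the open set associated with the atom $A_{j+1}$. Then $\D u_{j+1}\in U^+$ everywhere, so the construction continues. Moreover,
\begin{equation}\label{size}
\D u_{j+1}\in\Big[\frac jK,\,j+2\Big]^2\quad\text{in }\Omega_j,
\end{equation}
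and
\[
(1-2^{-j})\alpha_j^2|\Omega_j|\le|\Omega_{j+1}|\le(1+4\cdot2^{-j})\alpha_j^2|\Omega_j|.
\]
Together with \eqref{prod}, this gives
\begin{equation}\label{meas}
|\Omega_j|\simeq j^{-p_K}.
\end{equation}

\step{Conclusion of (i).}
On $\Omega_j\setminus\Omega_{j+1}$ we have $\D u_\ell=\D u_{j+1}$ for all $\ell>j$, and $\bigcap_j\Omega_j$ is a null set. Thus $\D u_\ell$ converges a.e. By \eqref{size}, on $\Omega_{j_0}$ both components of $\D u_\ell$ are bounded by the function which equals $j+2$ on $\Omega_j\setminus\Omega_{j+1}$. By \eqref{meas}, this function is in $L^r$ for all $r<p_K$. Therefore $u_\ell$ converges in $W^{1,2}_r(Q)$, for all $r<p_K$, to a function $u_\infty$ with $\D u_\infty\in\C$ a.e. and $u_\infty=u_{j_0}$ outside $\overline{\Omega_{j_0}}$. Finally, $\Delta u_\infty\ge j/K$ a.e.\ in $\Omega_j$, so
\[
|\{\Delta u_\infty\ge j/K\}\cap Q|\ge c\,j^{-p_K}\quad\text{for all }j\ge j_0.
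\]
Hence $\Delta u_\infty\notin L^{p_K}(Q)$, and $u\doteq u_\infty/j_0$ is the required function.

\step{Conclusion of (ii), assuming a claim.}
For $v\in C_c^\infty(Q)$ consider the open set $O(v)\doteq\{\D v\notin\C\}\subset\spt v$. We claim that, for $1<q\le\tilde q<q_K$ and $\delta>0$, there is $\varphi\in C_c^\infty(O(v))$ with
\begin{equation}\label{claim}\tag{Claim}
|\varphi|\le\delta,\qquad\int|\D\varphi|^q\le c_q\int_{O(v)}|\D v|^q,\qquad\int_{O(v+\varphi)}|\D(v+\varphi)|^{\tilde q}\le\delta,
\end{equation}
where $c_q\ge1$ depends only on $q$ and $K$.

Take exponents $1<r_j\uparrow q_K$ and $v_0\in C_c^\infty(Q)$ with $\max|v_0|=1$. Define $v_{j+1}\doteq v_j+\varphi_j$, where $\varphi_j$ is given by \eqref{claim} with $q=r_j$, $\tilde q=r_{j+1}$ and $\delta=4^{-j-1}/c_{r_{j+1}}$. All the $v_j$ are supported in $\spt v_0$, and for $j\ge1$
\[
\int|\D\varphi_j|^{r_j}\le4^{-j},\qquad\int\dist(\D v_j,\C)^{r_j}\le4^{-j}.
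\]
Since $r_j<2$, the sequence $v_j$ converges uniformly, and in $W^{1,2}_r$ for every $r<q_K$, to a function $u$ with $\D u\in\C$ a.e. As $\max|u-v_0|\le\frac13$, we have $u\not\equiv0$.

\step{Proof of the claim.}
Let $A\ne0$ and let $\rho$ be the largest absolute value of its coordinates. Splitting horizontally and vertically where necessary, we pass from $\delta_A$ to a laminate supported on the four points $(\pm\rho,\pm\rho)$. Two of them lie in $U$, and the other two are $\pm\frac\rho{j_0}\tilde A_{j_0}$. To the latter we apply the splittings \eqref{second}, multiplied by $\pm\frac\rho{j_0}$, for $j_0\le j<\ell$. We obtain a laminate $\nu_{A,\ell}$ with barycenter $A$, whose only atoms outside $U$ are $\pm\frac\rho{j_0}\tilde A_\ell$. By \eqref{prod}, $\nu_{A,\ell}(\{|B|>s|A|\})\le Cs^{-q_K}$ for all $s>0$, with $C=C(K)$. Consequently
\begin{equation}\label{moments}
\int|B-A|^q\,d\nu_{A,\ell}(B)\le C(q,K)|A|^q,\qquad
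\int_{\R^2\setminus U}|B|^{\tilde q}\,d\nu_{A,\ell}(B)\le C\ell^{\tilde q-q_K}|A|^{\tilde q}.
\end{equation}

Fix $\delta'>0$ and $z\in O(v)$. Put $A=\D v(z)$, which is nonzero, and choose $\ell$ such that the last term in \eqref{moments} is smaller than $\delta'$. For an open cube $V\subset O(v)$ centered at $z$, let $\varphi_V$ and $V^i$ be given by Lemma \ref{ind} for $\nu_{A,\ell}$ and some $\eps\le\delta$. On $V^i$, $\D(v+\varphi_V)$ differs from the $i$-th atom by at most the oscillation of $\D v$ in $V$. On the rest of $V$, whose measure is at most $\eps|V|$, it is bounded independently of $V$ and $\eps$. Since $U$ is open, for all sufficiently small $V$ and $\eps$ we deduce from \eqref{moments} that
\[
\int_V|\D\varphi_V|^q\le c_q\int_V|\D v|^q,\qquad\int_{V\cap O(v+\varphi_V)}|\D(v+\varphi_V)|^{\tilde q}\le\delta'|V|.
\]
By Vitali's theorem there are finitely many disjoint cubes of this kind such that the integral of $|\D v|^{\tilde q}$ over the remaining part of $O(v)$ is less than $\delta'$. The sum of the corresponding $\varphi_V$ satisfies \eqref{claim} if $\delta'(1+|Q|)\le\delta$. \qed

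\section{Proof of Theorem \ref{sharp}}

For $s>0$ consider Burkholder's function, written in the variables $(X,Y)$:
\[
F_s(X,Y)\doteq
\begin{cases}
-XY,&\text{if }\rho\le s,\\
s|X-Y|-s^2,&\text{if }\rho>s.
\end{cases}
\]
It is continuous, $F_s(X,Y)=s^2F_1(X/s,Y/s)$, and $|F_s|\le3\min\{\rho^2,s\rho\}$. In particular, $(X,Y)\mapsto\int F_s(X,Y)$ is continuous on $L^q\times L^q$ for $1\le q\le2$. We will use three properties of $F_1$:
\begin{enumerate}[(a)]
\item $F_1(X,Y)\ge|X-Y|-1$ everywhere;
\item $F_1(X,Y)\ge-XY$ if $|X-Y|\le2$;
\item $F_1$ is $1$-Lipschitz in each variable.
\end{enumerate}
Property (a) follows from $(1-X)(1+Y)\ge0$ and $(1+X)(1-Y)\ge0$ on $\{\rho\le1\}$, and (c) is clear. For (b), by symmetry it suffices to treat $X>1$. Then $Y>-1$, and $F_1\ge X-Y-1=-XY+(X-1)(1+Y)\ge-XY$.

\step{Bounded approximations.}
For $h>0$ define, on functions on $\R\times M$,
\[
(P_1u)(t)\doteq e^{-h^2}u(t-h),\qquad(P_2u)(t)\doteq e^{-hL}u(t),\qquad L_i\doteq\frac{I-P_i}h.
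\]
The operators $P_1,P_2$ commute and are contractions on every $L^p$. Moreover $P\doteq\frac12(P_1+P_2)$ has norm less than $1$, so $L_1+L_2=\frac2h(I-P)$ is invertible on every $L^p$. On $L^2$, $L_2$ is self-adjoint and nonnegative, and $\langle L_1v,v\rangle\ge0$. Hence
\begin{equation}\label{pos}
\int L_1v\,L_2v=\langle L_1L_2^{1/2}v,L_2^{1/2}v\rangle\ge0\qquad\text{for all }v\in L^2.
\end{equation}
If $w\in L^1$ and $\sigma$ is a function with $|\sigma|\le1$ and $\sigma w=|w|$, then
\begin{equation}\label{kato}
\int\sigma L_iw\ge\frac1h\big(\|w\|_{L^1}-\|P_iw\|_{L^1}\big)\ge0,\qquad i=1,2.
\end{equation}

\step{The main inequality.}
We show that
\begin{equation}\label{key}
\int F_s(L_1u,-L_2u)\ge0\qquad\text{for all }u\in L^1\cap L^2\text{ and }s>0.
\end{equation}
By scaling we may take $s=1$. Let $\tau(y)\doteq\sign(y)(|y|-h)^+$. This function is $1$-Lipschitz and vanishes at $0$. Thus
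\[
w\mapsto\tau\big((I-P)u+Pw\big)
\]
is a strict contraction of $L^1\cap L^2$. Let $w$ be its fixed point, and put $y\doteq(I-P)u+Pw$ and $v\doteq u-w$. Then $(L_1+L_2)v=\frac2h(y-\tau(y))$, and so
\begin{equation}\label{obst}
|(L_1+L_2)v|\le2,\qquad(L_1+L_2)v=2\sign w\quad\text{on }\{w\ne0\}.
\end{equation}
Define $\sigma_i\doteq\sign w$ on $\{w\ne0\}$, and $\sigma_i\doteq-\sign(L_iw)$ on $\{w=0\}$. We assert that
\begin{equation}\label{point}
F_1(L_1u,-L_2u)\ge L_1v\,L_2v+\sigma_1L_1w+\sigma_2L_2w\quad\text{a.e.}
\end{equation}
Where $w\ne0$, \eqref{obst} gives $L_1v\,L_2v\le\frac14(L_1v+L_2v)^2=1$. By (a) and \eqref{obst},
\[
F_1(L_1u,-L_2u)\ge\sign(w)(L_1+L_2)u-1=1+\sign(w)(L_1+L_2)w,
\]
which proves \eqref{point} there. Where $w=0$, we use (c), and then (b) together with \eqref{obst}:
\[
F_1(L_1u,-L_2u)\ge F_1(L_1v,-L_2v)-|L_1w|-|L_2w|\ge L_1v\,L_2v-|L_1w|-|L_2w|.
\]
This is again \eqref{point}. All terms in \eqref{point} are integrable, and \eqref{key} follows from \eqref{pos} and \eqref{kato}.

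\step{The $L^p$ estimate.}
Let $1<p<2$ and $\gamma\doteq p^*-1=\frac1{p-1}$. Since $XY=\rho m$ and $|X-Y|=\rho-m$,
\[
\int_0^\infty s^{p-3}F_s(X,Y)\,ds=\frac{\rho^{p-1}\big((2-p)\rho-pm\big)}{p(p-1)(2-p)}=\frac{\rho^{p-1}\big(\gamma|X-Y|-|X+Y|\big)}{p(2-p)}.
\]
The same integral with $|F_s|$ is at most $C\rho^p$. Next we recall Burkholder's inequality \cite{BUR}
\begin{equation}\label{burk}
\gamma^py^p-x^p\ge p^{2-p}(x+y)^{p-1}(\gamma y-x)\qquad\text{for }x,y\ge0.
\end{equation}
To check it, take $x=1-y$ and let $\psi(y)$ be the difference of the two sides. On $[0,1]$, $\psi$ is first convex and then concave. It vanishes together with $\psi'$ at $y=\frac{p-1}p$, which lies in the convex part. Finally $\psi(1)\ge0$, because $(p-1)^{p-1}p^{2-p}\le(p-1)^2+p(2-p)=1$.

We integrate \eqref{key} against $s^{p-3}ds$ and use \eqref{burk} with $x=|X+Y|$ and $y=|X-Y|$. This gives
\begin{equation}\label{disc}
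\|(L_1-L_2)u\|_{L^p}\le(p^*-1)\|(L_1+L_2)u\|_{L^p}
\end{equation}
for $u\in L^1\cap L^2$, and by density for all $u\in L^p$. The adjoint of $(L_1-L_2)(L_1+L_2)^{-1}$ is its conjugate under the reflection $t\mapsto-t$. Hence \eqref{disc} also holds for $2<p<\infty$, while for $p=2$ it is \eqref{pos}. If $u$ is as in the statement, then $L_1u\to\partial_tu$ and $L_2u\to Lu$ in $L^p$ as $h\to0$. This proves \eqref{ineq}.

\step{The case of the Laplacian.}
Let $S$ be the Fourier multiplier operator on $\R^{1+n}$ with symbol $\frac{i\xi_0-|\xi|^2}{i\xi_0+|\xi|^2}$, where $\xi_0$ is dual to $t$. Thus $S(\partial_t-\Delta)\varphi=(\partial_t+\Delta)\varphi$ for $\varphi\in C_c^\infty$, and $S$ is bounded on $L^p$ for $1<p<\infty$ \cite[Ch.~IV]{LSU}. The functions $(\partial_t-\Delta)\varphi$ are dense in $L^p$, since a tempered solution of the backward heat equation on $\R^{1+n}$ is a polynomial. Therefore
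\begin{equation}\label{normS}
\|S\|_{L^p\to L^p}\le p^*-1.
\end{equation}
Letting $h\to0$ in \eqref{key} for $u\in C_c^\infty$, and using density once more, we also obtain
\begin{equation}\label{keyS}
\int F_s\Big(\frac{Sg+g}2,\frac{Sg-g}2\Big)\ge0\qquad\text{for }g\in L^q(\R^{1+n}),\ 1<q\le2,\ s>0.
\end{equation}

\step{Optimality.}
Given $p>2$, choose $K$ with $p_K=p$, so that $1/k=p-1$. Let $\psi_\ell\doteq u_\ell-u_{j_0}\in C_c^\infty(Q)$, with $u_\ell$ as in the proof of Theorem \ref{examples}(i). Since $\D u_\ell\in\C$,
\[
\|(\partial_t-\Delta)\psi_\ell\|_{L^p}\le k\|(\partial_t+\Delta)\psi_\ell\|_{L^p}+C,
\]
and $\|(\partial_t+\Delta)\psi_\ell\|_{L^p}\to\infty$ by Fatou's lemma. Thus equality holds in \eqref{normS}. The case $p<2$ follows by duality, because $S^*$ is the conjugate of $S$ under time reflection. For $p=2$, $S$ is an isometry. \qed

\section{Proof of Theorem \ref{main}}

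\step{Reduction to an integral equation.}
By the classical theory \cite[Ch.~IV]{LSU}, for $1<p<\infty$ the map $u\mapsto g=\partial_tu-\Delta u$ is an isomorphism from $\{u\in W^{1,2}_p(\Pi):u(0,\cdot)=0\}$ onto $L^p(\Pi)$. Its inverse is given by Duhamel's formula, and so does not depend on $p$. In addition $\partial_tu+\Delta u=S_\Pi g$, where $S_\Pi g$ is obtained by extending $g$ by zero, applying $S$ and restricting to $\Pi$. Problem \eqref{CP} is therefore equivalent to
\begin{equation}\label{belt}
g-\mu S_\Pi g=\frac{2f}{1+a},\qquad\text{where }\mu\doteq\frac{a-1}{a+1},\quad|\mu|\le k.
\end{equation}
Hence it is well posed in $W^{1,2}_p$ if and only if $I-\mu S_\Pi$ is invertible on $L^p(\Pi)$.

\step{The range $q_K<p<p_K$.}
Here $k(p^*-1)<1$. By \eqref{normS}, $I-\mu S_\Pi$ is inverted by its Neumann series.

\step{The range $p\ge p_K$.}
Let $Q\Subset(0,T/2)\times\R^n$ be a ball, and let $u$ and $a$ be given on $Q$ by Theorem \ref{examples}(i). Extend $a$ to the reflected ball by $a(T-t,x)=a(t,x)$, and set $a=1$ elsewhere. The function $\psi\doteq u-t-\frac{|x|^2}{2n}$, extended by zero outside $Q$, lies in $W^{1,2}_2(\Pi)$. It solves \eqref{CP} with the bounded and compactly supported datum $f=(a-1)\mathbf 1_Q$.

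Suppose that $v\in W^{1,2}_p(\Pi)$ solves the same problem for some $p\ge p_K$. Then $\partial_tv-\Delta v=f+(a-1)\Delta v$ has compact support, and thus belongs to $L^2$. So $v\in W^{1,2}_2(\Pi)$, and $v=\psi$ by uniqueness for $p=2$. This is impossible, since $\Delta\psi\notin L^{p_K}(Q)$.

\step{The range $1<p\le q_K$.}
We keep the same coefficient. Let $R$ be the operator induced by $t\mapsto T-t$. It commutes with $\mu$, and $S_\Pi^*=RS_\Pi R$. If $I-\mu S_\Pi$ were invertible on $L^p$, then its adjoint $R(I-S_\Pi\mu)R$ would be invertible on $L^{p'}$, where $p'=\frac p{p-1}\ge p_K$. But then $I+\mu(I-S_\Pi\mu)^{-1}S_\Pi$ would be an inverse of $I-\mu S_\Pi$ on $L^{p'}$, contrary to the previous step. \qed

\section{Proof of Theorem \ref{reg} and Corollary \ref{div}}

\step{Injectivity at the lower endpoint.}
We first show that, if $|\mu|\le k$, then $I-\mu S$ is injective on $L^{q_K}(\R^{1+n})$. Let $g=\mu Sg$, and set $X\doteq\frac12(Sg+g)$, $Y\doteq\frac12(Sg-g)$. Then $(X,Y)\in\C$, that is, $m\ge\rho/K$. Define
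\[
\Phi_s(\rho)\doteq
\begin{cases}
\frac12\rho^2,&\text{if }\rho\le s,\\
s\rho-\frac12s^2,&\text{if }\rho>s,
\end{cases}
\qquad\text{so that}\qquad\partial_s\Phi_s(\rho)=(\rho-s)^+.
\]
Since $-XY\le-\rho^2/K$ and $|X-Y|\le(1-1/K)\rho$, a direct computation gives
\[
KF_s(X,Y)\le(K+1)s\,\partial_s\Phi_s(\rho)-2\Phi_s(\rho).
\]
By \eqref{keyS}, the $C^1$ function $J(s)\doteq\int\Phi_s(\rho)$ satisfies $(K+1)sJ'\ge2J$. As $\frac2{K+1}=2-q_K$, this says that $s^{q_K-2}J(s)$ is nondecreasing. On the other hand, $s^{q_K-2}\Phi_s(\rho)$ is bounded by $\rho^{q_K}$ and tends to $0$ pointwise as $s\to\infty$. By dominated convergence $J\equiv0$, and so $g=0$.

\step{All exponents below $p_K$.}
Suppose that $u\in W^{1,2}_{r,\loc}(\Omega)$ for some $r\ge q_K$. By the parabolic Sobolev embedding \cite[Ch.~II, Lemma 3.3]{LSU}, $u,\nabla u\in L^{\tilde r}_\loc$ whenever $\frac1r>\frac1{\tilde r}>\max\{0,\frac1r-\frac1{n+2}\}$. Take $\eta\in C_c^\infty(\Omega)$, put $w\doteq\eta u$, and redefine $a=1$ outside $\spt\eta$. With $\mu$ as in \eqref{belt}, the function $g\doteq\partial_tw-\Delta w$ satisfies $Sg=\partial_tw+\Delta w$ and
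\begin{equation}\label{loc}
g-\mu Sg=\tilde f\doteq\frac2{1+a}\big(u\,\partial_t\eta-2a\nabla u\cdot\nabla\eta-au\Delta\eta\big)\in L^{\tilde r}.
\end{equation}
If $\tilde r<p_K$, then by \eqref{normS} the same equation has a solution $\tilde g\in L^{\tilde r}(\R^{1+n})$. Both $g$ and $\tilde g$ are supported in $\spt\eta$, and hence belong to $L^{q_K}$. The previous step gives $g=\tilde g$, so $w\in W^{1,2}_{\tilde r}$. Repeating this argument finitely many times, we find that $u\in W^{1,2}_{r,\loc}$ for every $r<p_K$. Consequently \eqref{loc} holds with some $\tilde r>p_K$.

\step{The upper endpoint.}
Let now $(X,Y)\doteq\D w$. These functions have compact support and lie in $L^r$ for all $r<p_K$, in particular in $L^2$. Moreover $\int XY=0$, by approximation and integration by parts. Applying \eqref{keyS} to $w(-t,x)$, we get $\int F_s(-X,Y)\ge0$. Since $|X+Y|=\rho+m$,
\[
F_s(-X,Y)-XY=(\rho-s)^+(s-m),
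\]
and therefore $\int(\rho-s)^+(m-s)\le0$. From \eqref{loc} we have $\rho-m\le k(\rho+m)+|\tilde f|$, which implies $m\ge\rho/K-|\tilde f|$. Thus
\[
\int(\rho-s)^+\Big(\frac\rho K-s\Big)\le\int(\rho-s)^+|\tilde f|.
\]
In terms of $\Psi(s)\doteq\int\big((\rho-s)^+\big)^2$, this reads
\[
(p_K-2)\Psi(s)+s\Psi'(s)\le p_K\int(\rho-s)^+|\tilde f|.
\]
We multiply by $s^{p_K-3}$ and integrate from $0$, to obtain
\[
s^{p_K}|\{\rho>2s\}|\le s^{p_K-2}\Psi(s)\le C(K)\int\rho^{p_K-1}|\tilde f|.
\]
The last integral is finite by H\"older's inequality, because $(p_K-1)\frac{\tilde r}{\tilde r-1}<p_K$. Hence $\D(\eta u)\in L^{p_K,\infty}$ for every $\eta$, and Theorem \ref{reg} is proved.

\step{Equations in divergence form.}
Let $v$ be as in Corollary \ref{div}. The form $v\,dx+a\partial_xv\,dt$ is closed. So, on any rectangle compactly contained in the domain, there is $u\in W^{1,2}_{q_K}$ with $\partial_xu=v$ and $\partial_tu=a\partial_x^2u$. Theorem \ref{reg} then gives $\partial_xv\in L^{p_K,\infty}_\loc$.

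Conversely, if $u$ is one of the functions of Theorem \ref{examples} with $n=1$, then $v=\partial_xu$ solves $\partial_tv=\partial_x(a\partial_xv)$. In case (i), $\partial_xv\in L^2\setminus L^{p_K}_\loc$. In case (ii), $v,\partial_xv\in L^r$ for all $r<q_K$, but $\partial_xv\notin L^2_\loc$. Indeed, otherwise the compactly supported function $u$ would satisfy $\int a|\partial_x^2u|^2=\int\partial_tu\,\partial_x^2u=0$, and would vanish identically. \qed

\end{document}
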